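# The geography of simply connected surfaces up to a bounded distance from the Bogomolov–Miyaoka–Yau line

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all large χ, every integer c with 2χ − 6 ≤ c ≤ 9χ − 660 is the K² of a simply connected minimal complex surface of general type with χ(𝒪) = χ. This solves the geography problem for simply connected surfaces outside finitely many lines parallel to the Bogomolov–Miyaoka–Yau line. We also construct infinitely many simply connected surfaces with K² = 9χ − 43. Analogous results are proved for spin surfaces and for symplectic 4-manifolds with prescribed fundamental group.

## 1. Introduction

Write e for the Euler characteristic, σ for the signature, and χ = (e + σ)/4. A minimal complex surface of general type satisfies 2χ − 6 ≤ K² ≤ 9χ. Surfaces on the Bogomolov–Miyaoka–Yau (BMY) line K² = 9χ are ball quotients, so they are not simply connected. The simply connected geography problem asks whether this is the only additional restriction (see [RU, §1]). We measure the distance from the BMY line by

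$$\delta=9\chi-K^2=(3e-K^2)/4=\chi-\sigma .$$

### Previous results

Persson [Pe, Theorem 3] proved that, for some constant C₀, every pair of positive integers with

$$2\chi-6\le c\le 8\chi-C_0\chi^{2/3}\tag{1}$$

is the pair (χ, K²) of a simply connected minimal surface of general type. Examples of positive signature were found by Moishezon and Teicher [MT]. Further examples are due to Chen [C1], Persson, Peters and Xiao [PPX], and Urzúa [U]. Roulleau and Urzúa [RU] proved that the ratios K²/e of simply connected surfaces are dense in [2, 3].

The theorem of [RU] concerns ratios, not prescribed pairs (χ, K²). The invariants of its surfaces approaching the BMY line are computed in [FHP, §2]. For them δ grows like χ^{3/5}.

The known symplectic results are also asymptotic. Stipsicz [St] approached the BMY line with simply connected manifolds. Baldridge and Kirk [BK] and J. Park [Pa] did so with arbitrary fundamental group.

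In the spin case the error term has been studied closely. A form has the *∞²-property* if it is the intersection form of infinitely many symplectic and infinitely many nonsymplectic closed 4-manifolds, all simply connected, irreducible and pairwise nondiffeomorphic. For even s ≥ 0, let Λ_s be the least positive odd integer such that sE₈ ⊕ qH has this property for all odd q ≥ Λ_s. Akhmedov, Park and Urzúa [APU] proved Λ_s ≤ 8s + O(s^{6/7}). Fushida-Hardy, Harris and Park [FHP] recently obtained Λ_s ≤ 8s + O(s^{4/5} log² s), assuming Cramér's conjecture on prime gaps. They also note that the conjectural symplectic BMY inequality implies Λ_s ≥ 8s − 1.

### New results

We replace these growing error terms by constants.

**Theorem 1.** Every pair of integers with

$$6\chi+400\le c\le 9\chi-660$$

is the pair (χ, K²) of a non-spin simply connected minimal surface of general type. Consequently, for all sufficiently large χ, every integer c with 2χ − 6 ≤ c ≤ 9χ − 660 is realized by a simply connected minimal surface of general type.

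**Theorem 2.** For every odd k ≥ 1 there is a simply connected minimal surface of general type with χ = 24k² + 17 and K² = 9χ − 43.

**Theorem 3.** Every pair of integers with 8χ ≤ c ≤ 9χ − 3100 and c ≡ 8χ (mod 16) is realized by a spin simply connected minimal surface of general type.

The congruence in Theorem 3 is necessary by Rokhlin's theorem.

**Theorem 4.**

(a) For every finitely presented group G there is a constant C_G such that every pair of integers with 8χ ≤ c ≤ 9χ − C_G is the pair (χ, c₁²) of a closed minimal symplectic 4-manifold with fundamental group G. If G is a quotient of ℤ², one can take C_G = 696.

(b) Λ_s ≤ 8s + 6271 for every even s ≥ 0.

The upper bounds in Theorems 1 and 3 are optimal up to the additive constants, which we have not tried to minimize. We do not determine which points of the remaining strip occur, and we do not address the symplectic BMY conjecture.

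### Method

Theorem 4 uses a construction of Torres [To], and our overall strategy resembles the one that he, building on [ABBKP], uses in negative signature. One starts with blocks that are not simply connected. One changes the fundamental group by regluing neighbourhoods of square-zero surfaces, with a controlled effect on the Chern numbers. One then fills the lattice by additive moves.

For Theorems 1–3 we work holomorphically, along fibres of genus 37. Our blocks are modelled on ball quotients that fibre over an *elliptic* curve. Such a base has unramified covers of every degree that still have genus one. A bounded number of modified fibres therefore suffices to kill the fundamental group of an arbitrarily large surface.

Base change of fibred ball quotients was used by Sommese [So] and Chen [C2] to construct irregular surfaces. Our family of curves was derived from the Deligne–Mostow lattice [DM] with weights (3, 5, 5, 5, 6)/12. The use of a symmetry of order three was suggested by the Albanese fibration of the Cartwright–Steger surface [CKY]. Killing π₁ with a simply connected fibre is a standard device [X, RU]. The proofs below use no facts about lattices.

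Throughout, ζ_r = exp(2π√−1/r) and ω = ζ₃. Between divisors, ≡ denotes numerical equivalence.

## 2. A family of curves of genus 37

Consider the degree four rational function

$$R(\eta)=\frac{\eta(\eta^3+8)}{4(\eta^3-1)} .$$

Direct calculation gives

$$R^3-1=\frac{(\eta^6-20\eta^3-8)^2}{64(\eta^3-1)^3},\qquad R(\omega\eta)=\omega R(\eta),\qquad R(-2/\eta)=1/R(\eta).$$

The six roots η₁, …, η₆ of the sextic are distinct and nonzero. They are all the critical points of R, and two lie over each cube root of unity. Put

$$\varphi(\eta,\lambda)=\frac{R(\eta)^3-1}{(R(\eta)-\lambda)^3}.$$

Then

$$\varphi(\omega\eta,\omega\lambda)=\varphi(\eta,\lambda),\qquad \varphi(-2/\eta,1/\lambda)=\lambda^3\varphi(\eta,\lambda).\tag{2}$$

For λ ∈ ℂ with λ³ ≠ 1, the function φ(·, λ) has six double zeros and four triple poles. So the smooth projective curve

$$F_\lambda:\quad y^{12}=\varphi(\eta,\lambda)$$

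is connected, and 2g − 2 = 12(−2 + 6·5/6 + 4·3/4) = 72.

The group ⟨ζ₁₂⟩ acts by multiplying y. The points with nontrivial stabilizer are:

- the 12 zeros of y, with stabilizer of order 6 and local coordinate y;
- the 12 poles of y, with stabilizer of order 4 and local coordinate 1/y.

**Proposition 5.** Let B be a smooth projective curve of genus g_B. Let λ: B → ℙ¹ have degree d ≥ 1, with ramification index exactly 3 at every point where λ³ = 1. Let p ∈ ℂ(B)^×. Suppose that 12 divides ord(p) wherever λ is finite, and that 12 divides ord(λ³p) at the poles of λ.

Then the curve p·y¹² = φ(η, λ) over ℂ(B) has a smooth projective model Z → B with the following properties.

1. Away from the d points where λ³ = 1, it is locally a pullback of the family F_λ. Near a pole of λ one uses the coordinates (−2/η, 1/λ).
2. Each of the other d fibres has a component of multiplicity one and no rational component.
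3. Let F be a fibre, and let Σ_Z be the reduced horizontal curve lying over η ∈ {η₁, …, η₆}. Then

$$K_Z\equiv 6\Sigma_Z+\left(2g_B-2+\tfrac{3d}{4}\right)F,$$

$$K_Z^2=144(2g_B-2)+72d,\qquad e(Z)=72(2g_B-2)+24d .$$

**Proof.** Let W = B × ℙ¹, with fibre class f and constant section class s₀. By (2) and the hypothesis on p, the cyclic cover of W defined by the equation has no vertical branch components. It is branched with index 6 along Σ = B × {η₁, …, η₆}, and with index 4 along Γ = {R(η) = λ}. We have Σ ≡ 6s₀ and Γ ≡ 4s₀ + df, so

$$K_W+\tfrac56\Sigma+\tfrac34\Gamma\equiv\Sigma+\left(2g_B-2+\tfrac{3d}4\right)f.\tag{3}$$

Where λ³ ≠ 1, the curves Σ and Γ are disjoint and unramified over B. Absorbing a local twelfth root of p, or of λ³p, into y gives (1).

In each fibre with λ³ = 1, the curves Σ and Γ meet at two points. At such a point let ε be the value of λ. Choose local coordinates with R − ε = v² and λ − ε = s³. After rescaling y, the equation is

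$$y^{12}=v^2/(v^2-s^3)^3 .$$

Let W′ → W be the weighted blow-up of these 2d points, with weights (2, 3) on (s, v). Let Z be the normalization of W′ in the cover.

Each blow-up has two quotient charts with coordinates (α, β). The exceptional curve E is given by α = 0. With Y = αy, the charts are as follows.

| (s, v) | equation | action of the chart group on (α, β, Y) |
|---|---|---|
| (α², α³β) | Y¹² = β²/(β² − 1)³ | multiplication by −1 |
| (α²β, α³) | Y¹² = 1/(1 − β³)³ | multiplication by ω |

The equations do not involve α. So the normalized covers of both charts are smooth, and E is not a branch component.

The chart groups can have fixed points only over α = β = 0. In the first chart there are two such points. They are distinguished by the sign of Y⁶/β, and they are interchanged. In the second chart Y ≠ 0 at these points. Both actions are therefore free, and Z is smooth.

Let Σ′, Γ′ and C be the strict transforms of Σ, Γ and the fibre in question. Each meets E in one point. These three points have 1, 3 and 4 preimages in Z respectively, and all other points of E have 12. The reduced preimage of E is thus a smooth connected curve with Euler characteristic −12 + 8 = −4.

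The components over C have multiplicity one. Each is a Galois cover of C with ramification index 6 over the four points of C ∩ Σ′, so it is not rational. This proves (2).

Counting preimages over C minus six points, over C ∩ Σ′, and over the two exceptional curves, the singular fibre has Euler characteristic

$$12\cdot(-4)+4\cdot2+2\cdot(-4)=-48 .$$

This exceeds e(F) = −72 by 24, which gives the formula for e(Z).

Finally, E² = −1/6 and E has discrepancy 4. It appears with coefficients 3 and 6 in the pullbacks of Σ and Γ. Since 4 − (5/6)·3 − (3/4)·6 = −3, equation (3) gives

$$K_{W'}+\tfrac56\Sigma'+\tfrac34\Gamma'\equiv\Sigma'+\left(2g_B-2+\tfrac{3d}4\right)f .$$

The left side pulls back to K_Z, and Σ′ pulls back to 6Σ_Z. We have Σ′² = −2d·9/6 = −3d and Σ′·f = 6. Squaring and multiplying by 12 gives K_Z². ∎

Note that K_Z² = 3e(Z) when g_B = 1.

## 3. Fibrations over the projective line

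### 3.1 The construction

Call μ ∈ ℂ(t) *admissible* if it has degree 3n ≥ 3 and μ⁻¹(1) consists of n points of ramification index 3.

**Lemma 6.** Let μ be admissible. A smooth projective curve carrying nonconstant functions t and λ with λ³ = μ(t) is not rational.

**Proof.** Every point over a cube root of unity has ramification index at least 3 for λ. The total ramification of λ is therefore at least 2 deg λ. Apply the Riemann–Hurwitz formula. ∎

Fix an admissible μ and a function p ∈ ℂ(t)^×. The *type* of P ∈ ℙ¹ is the pair (i, b) ∈ ℤ/3 × ℤ/12 given by

$$i=|\operatorname{ord}_P\mu|,\qquad b=\begin{cases}\operatorname{ord}_P p&\text{if }\mu(P)\neq\infty,\\ \operatorname{ord}_P(\mu p)&\text{if }\mu(P)=\infty.\end{cases}$$

Every divisor of degree zero on ℙ¹ is principal. Hence, by choosing p, we can prescribe any finitely supported function b satisfying

$$3n+\sum_P b(P)\equiv0\pmod{12}.\tag{4}$$

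We always take b = 0 on μ⁻¹(1). Let m = m(P) be the order of (i, b), and call P *special* if m > 1.

By Lemma 6, the cover λ³ = μ(t) is irreducible and has at least three branch points. These are the points with i ≠ 0. By the Bundgaard–Nielsen–Fox theorem [Fo], any ramification indices at three or more points of ℙ¹ are realized by a finite Galois cover. Take one with index m(P) at every P, and form its compositum with λ³ = μ(t).

The result is a Galois cover B → ℙ¹, with group H say. It has the same ramification indices, because 3 divides m(P) when i ≠ 0. The functions λ and p on B satisfy the hypotheses of Proposition 5, with d = n|H|. Let Z → B be the resulting fibration.

In the coordinate ξ = η/λ, the equation of Z is defined over ℂ(t):

$$p\,y^{12}=\frac{(\mu^2\xi^6-20\mu\xi^3-8)^2}{\mu\,(\mu\xi^4-4\mu\xi^3+8\xi+4)^3}.$$

So H acts birationally on Z, fixing ξ and y. The action is biregular, because Z → B is relatively minimal and relatively minimal models are unique.

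Put V = Z/H, and let ν: S → V be the minimal resolution. The surface S is fibred over ℙ¹. We write F for a general fibre and F_P for the fibre over P. Over a nonspecial point, S is locally isomorphic to Z.

### 3.2 The special fibres

Let P have type (i, b). If P is a pole of μ, replace (η, λ, p) by (−2/η, 1/λ, μp), as (2) allows.

Choose a coordinate τ at a point of B over P such that τ^m is a coordinate at P. Replace y by p^{1/12}y, so that the equation becomes y¹² = φ(η, λ). Up to units that are functions of τ^m, we have λ = τ^{m·|ord μ|/3} and p^{1/12} = τ^{m·ord(p)/12}. The stabilizer of the fibre is therefore generated by

$$\gamma(\tau,\eta,y)=(\zeta_m\tau,\ \omega^i\eta,\ \zeta_{12}^b\,y).\tag{5}$$

Its restriction to the central fibre has order m. Thus H acts freely on Z outside a finite set.

Suppose a point has stabilizer of order r, and γ^{m/r} multiplies a local fibre coordinate by ζ_r^q. Its image in V is a singularity of type (1/r)(1, q). We now list these points.

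**Case i = 0.** Write b = (12/m)b′. The zeros of y give 12r/m singularities (1/r)(1, b′), where r = gcd(m, 6). The poles of y give 12r/m singularities (1/r)(1, −b′), where r = gcd(m, 4). Here r = 1 means a smooth point.

**Case i ≠ 0.** The fibre is F₀: y¹² = 1 − R⁻³. Points with η ≠ 0, ∞ have stabilizer contained in ⟨γ³⟩, and γ³ multiplies y by ζ₄^b.

Over η = ∞ lie twelve points, given by y¹² = 1, with local coordinate 1/η. Over η = 0 lie three of the poles of y. They are distinguished by the value of y⁴η, which γ multiplies by ω^{b+i}. We need two subcases.

- *Suppose 3 divides b.* The points over ∞ give 36/m singularities (1/3)(1, −im/3). The three points over 0 are permuted cyclically, so all other stabilizers lie in ⟨γ³⟩. For m = 3 there are no further singularities. For m = 6 there are eight of type (1/2)(1, 1). For m = 12 there are two of type (1/2)(1, 1) and four of type (1/4)(1, −b).
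- *Suppose b ∈ {4, 8}.* Then m = 3, and no point over ∞ is fixed. If 3 divides b + i, the points over 0 give three singularities (1/3)(1, −b/4). Otherwise the action is free.

Only two kinds of singularity will occur for the types we use:

- A_{r−1} = (1/r)(1, −1), resolved by a chain of r − 1 curves of square −2. Put κ = 0 and ϵ = r − 1/r.
- [r] = (1/r)(1, 1), resolved by one curve of square −r and discrepancy −(r − 2)/r. Put κ = −(r − 2)²/r and ϵ = 2 − 1/r.

Here κ is the change in K² under resolution, and ϵ is the Euler characteristic of the exceptional set minus 1/r. Summing over the singularities above P, define

$$K_P=144\left(1-\tfrac1m\right)+\sum\kappa,\qquad e_P=72\left(1-\tfrac1m\right)+\sum\epsilon,\qquad \delta_P=\frac{3e_P-K_P}4 .$$

The fibre F_P consists of a smooth central curve of multiplicity m, with the resolution chains attached transversally. The chain of a point with stabilizer of order r ends in a curve of multiplicity m/r. The genus g₀ of the central curve satisfies

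$$72=m\Bigl(2g_0-2+\sum(1-1/r)\Bigr).$$

These rules give the following table.

| type | m | singularities | g₀ | K_P | e_P | δ_P |
|---|---|---|---|---|---|---|
| (0,3) | 4 | 6A₁ + 12A₃ | 4 | 108 | 108 | 54 |
| (0,6) | 2 | 24A₁ | 13 | 72 | 72 | 36 |
| (0,7) | 12 | 6[6] + 4[4] | 0 | 112 | 84 | 35 |
| (0,8) | 3 | 12A₂ | 9 | 96 | 80 | 36 |
| (0,9) | 4 | 6A₁ + 12[4] | 4 | 96 | 84 | 39 |
| (1,0) | 3 | 12A₂ | 9 | 96 | 80 | 36 |
| (1,4) | 3 | none | 13 | 96 | 48 | 12 |
| (1,8) | 3 | 3[3] | 12 | 95 | 53 | 16 |
| (1,9) | 12 | 3A₂ + 2A₁ + 4A₃ | 1 | 132 | 92 | 36 |
| (2,0) | 3 | 12[3] | 9 | 92 | 68 | 28 |
| (2,3) | 12 | 3[3] + 2A₁ + 4[4] | 1 | 127 | 81 | 29 |
| (2,4) | 3 | 3A₂ | 12 | 96 | 56 | 18 |
| (2,6) | 6 | 6A₂ + 8A₁ | 3 | 120 | 88 | 36 |

From now on, all special points have types in this table.

### 3.3 Invariants, minimality and fundamental group

**Proposition 7.**

(a) The invariants of S are

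$$K_S^2=72n-288+\sum K_P,\qquad e(S)=24n-144+\sum e_P,\qquad \delta(S)=-36+\sum\delta_P .$$

(b) If n ≥ 3, then S is minimal and of general type.

(c) Suppose some point has type (0,7). If at most one point has type (1,4), then S is simply connected. If no point has type (1,4), then S ∖ F is also simply connected.

The important feature of (a) is that δ(S) does not depend on n.

**Proof.** (a) We have d = n|H| and 2g_B − 2 = |H|(−2 + ∑(1 − 1/m(P))). Since H acts freely outside a finite set,

$$K_S^2=K_Z^2/|H|+\sum\kappa,\qquad e(S)=e(Z)/|H|+\sum\epsilon .$$

Now apply Proposition 5.

(b) Let Σ_V be the image of Σ_Z. Write K_S = ν\*K_V − ∑D_P, where D_P is supported on the exceptional curves over P. Proposition 5 gives

$$K_S\equiv6\nu^*\Sigma_V+\left(\tfrac{3n}4-2\right)F+\sum_P\Bigl(\bigl(1-\tfrac1{m(P)}\bigr)F_P-D_P\Bigr).\tag{6}$$

The coefficients of D_P are 0 or 1 − 2/r, with r ≤ m(P). So for n ≥ 3 the right side of (6) is effective. An irreducible curve with K_S·C < 0 would be a component of this divisor with C² < 0, and hence a smooth rational (−1)-curve.

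No fibre contains such a curve. For nonspecial fibres this follows from Proposition 5. In special fibres, the exceptional curves have square at most −2. The central curve is rational only for type (0,7). There the relation C·F_P = 0 reads 12C² + 6·2 + 4·3 = 0, so C² = −2.

On a component of Σ_V, the function λ = η_j/ξ satisfies λ³ = μ(t) for a suitable j. By Lemma 6 this component is not rational.

Thus K_S is nef. There are at least three special points, each with K_P ≥ 72, so K_S² > 0 by (a).

(c) Let F lie over P₀. Let U be the complement in ℙ¹ of P₀, the special points and μ⁻¹(1). The preimage of U is a fibre bundle, and its fundamental group surjects onto π₁(S ∖ F).

A fibre of type (0,7) is a tree of spheres. It has a simply connected neighbourhood, which contains a smooth fibre. So the fundamental group of a smooth fibre maps trivially, and π₁(S ∖ F) is a quotient of π₁(U). The latter group is generated by loops ℓ_P around the deleted points P ≠ P₀.

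A small disc transverse to a component of multiplicity k in F_P gives the relation ℓ_P^k = 1. Except for type (1,4), the multiplicities in each fibre have greatest common divisor 1. This follows from Proposition 5 for nonspecial fibres, and from the numbers m/r in the table for special ones.

So every ℓ_P is trivial unless P has type (1,4). If there is just one such point, its loop equals the inverse of a loop around P₀ in π₁(S ∖ F), and it dies in π₁(S). ∎

**Proposition 8.** Suppose the special points consist of N₇ ≥ 1 points of type (0,7), N₉ points of type (0,9), and N′ points with types among (0,8), (1,0) and (2,4). If

$$9n+N_7+3N_9+8N'\equiv0\pmod{24},\tag{7}$$

then S is spin.

**Proof.** The horizontal part of (6) is six times an integral divisor. We compute the part of (6) supported over each special point. Let C be the central curve. Let E₀ and E_∞ be the sums of the exceptional curves coming from the zeros and the poles of y.

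The curve Σ_V meets the fibre exactly in the images of the zeros of y. When such a point is a singularity [r], with A₁ = [2], the exceptional curve has coefficient 1/r in ν\*Σ_V.

For type (0,7) we have F_P = 12C + 2E₀ + 3E_∞. The contribution is

$$E_0+\tfrac{11}{12}F_P-\tfrac23E_0-\tfrac12E_\infty=10C+2E_0+2E_\infty+\tfrac1{12}F_P .$$

For type (0,9) we have F_P = 4C + 2E₀ + E_∞. The contribution is

$$3E_0+\tfrac34F_P-\tfrac12E_\infty=2C+4E_0+\tfrac14F_P .$$

For the other three types all singularities are A₂. So D_P = 0, and 3Σ_V is Cartier near the fibre. The contribution is (2/3)F_P plus twice an integral divisor.

Hence, for some integral divisor L,

$$K_S\equiv2L+\tfrac1{12}\left(9n+N_7+3N_9+8N'\right)F .$$

By (7) the coefficient of F is an even integer. Since S is simply connected, numerically equivalent integral divisors have the same class in H²(S; ℤ). So w₂(S) = 0. ∎

## 4. Proofs of Theorems 1–3

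**Lemma 9.**

(a) For every k ≥ 1 there is an admissible μ with n = 3k², having exactly three points with i = 1 and none with i = 2.

(b) For n ≥ 2 and 0 ≤ w ≤ n − 1 there is an admissible μ of degree 3n, having exactly 2 + w points with i = 1 and 2 + w points with i = 2.

**Proof.** (a) Let T = ℂ/ℤ[ω]. Identify T/⟨ω⟩ with ℙ¹ so that the three fixed points of ω map to 0, 1 and ∞, with the origin mapping to 0. Multiplication by 3k descends to a Lattès map μ of degree 9k².

The local degree of μ at the image of z is |Stab(3kz)|/|Stab(z)|. Multiplication by 3 kills all three fixed points. So μ has three simple zeros, and every other point over 0, 1 or ∞ has local degree 3.

(b) Draw n − 1 parallel circles on the sphere, with one black and one white vertex on each. Join the white vertex of each circle to the black vertex of the next by an edge. In each of the two end discs, attach a path of two edges with alternating colours. Attach one path to the black vertex of the first circle, and the other to the white vertex of the last circle.

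This connected bipartite graph has 3n edges and n faces. Each face is a disc with six sides. In each colour there are n − 1 vertices of valence 3, one of valence 2 and one of valence 1.

By the Riemann existence theorem, the graph defines a rational function of degree 3n. Its zeros and poles are the black and white vertices, with orders equal to the valences. Each face contains one point over 1, of index 3. This settles the case w = 0.

For w > 0, let ρ₀ρ₁ρ_∞ = 1 be the monodromy of this function. Factor w of the 3-cycles of ρ₀ into two transpositions each. This gives ρ₀ = θρ₀′, where θ is a product of w disjoint transpositions. In ρ₀′, each chosen 3-cycle is replaced by a transposition and a fixed point.

The tuple (θ, ρ₀′, ρ₁, ρ_∞) is transitive, has product 1, and has the same total ramification as before. It therefore defines a cover of genus zero, with θ placed over a fourth branch value. This is the required function. ∎

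Special points with i = 0 can be placed anywhere outside μ⁻¹{0, 1, ∞}.

### Proof of Theorem 2

Take μ from Lemma 9(a), with k odd. Give its three simple zeros the types (1,8), (1,8) and (1,4), and add one point of type (0,7). Condition (4) holds, because 9k² + 27 ≡ 0 (mod 12).

By Proposition 7, the surface S is simply connected, minimal and of general type, with

$$K_S^2=72n+110,\qquad e(S)=24n+94 .$$

Hence χ = 8n + 17 = 24k² + 17 and δ = 43. ∎

### Proof of Theorem 1

We use Lemma 9(b) with w = 5, which is available for every n ≥ 6. Start with the following list of types:

$$\text{one }(0,7),\qquad\text{seven }(1,0),\qquad\text{five }(2,0),\qquad\text{two }(2,4).$$

For this list ∑b = 15 and ∑(K_P − e_P) = 340. The formulas of Proposition 7(a) give χ = 8n + 175 and δ = 427.

For the moment, regard those formulas as functions of a list and an integer n satisfying (4). A list determines δ. It also determines n modulo 4, and hence χ modulo 32. Put h = χ + δ ∈ ℤ/32.

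We modify the list by the moves below. The change Δn is read from (4), and Δχ = 8Δn + Δ∑(K_P + e_P)/12.

| move | number of uses | Δn mod 4 | Δδ | Δh mod 32 | Δ∑(K_P − e_P) |
|---|---|---|---|---|---|
| M₁: replace (2,0) by (2,3) | ≤ 3 | −1 | 1 | −3 | 22 |
| M₂: replace (2,0) by (2,6) | ≤ 2 | 2 | 8 | 28 | 8 |
| M₃: add (0,9) | ≤ 5 | 1 | 39 | 30 | 12 |
| M₄: add (0,3) | ≤ 1 | −1 | 54 | 0 | 0 |
| M₅: replace (1,0) by (1,9) | ≤ 7 | 1 | 0 | 12 | 24 |
| M₆: add (0,6) | any | 2 | 36 | 0 | 0 |

Let (χ\*, c\*) be a pair in the stated range. Put δ\* = 9χ\* − c\* ≥ 660 and h\* = χ\* + δ\*.

1. The move M₁ changes h + 2δ by −1 modulo 4, and all other moves preserve it modulo 4. Use M₁ to arrange h + 2δ ≡ h\* + 2δ\* (mod 4).
2. Use M₂ to arrange δ ≡ δ\* (mod 3).
3. The numbers 39j + 54j′, with 0 ≤ j ≤ 5 and 0 ≤ j′ ≤ 1, represent all multiples of 3 modulo 36. Use M₃ and M₄ to arrange δ ≡ δ\* (mod 36). By step 1 we now have h ≡ h\* (mod 4).
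4. Since 12 generates 4ℤ/32ℤ, we can use M₅ to arrange h ≡ h\* (mod 32).
5. At this point δ ≤ 427 + 3 + 16 + 195 + 54 = 695 < δ\* + 36. So δ ≤ δ\*, and we use M₆ to reach δ = δ\*.

The final list has δ = δ\* and χ ≡ χ\* (mod 32). So there is an integer n satisfying (4) for which the formulas give exactly (χ\*, c\*).

It remains to check that n ≥ 6. For the final list,

$$\sum(K_P-e_P)\le340+66+16+60+168=650 .$$

Since K² − e = 2(K² − 6χ), we obtain

$$800\le2(c^*-6\chi^*)\le48n-144+650 .$$

Hence n ≥ 7, and the list is realized by some μ and p.

By Proposition 7, the surface S is simply connected, minimal and of general type. Moreover S ∖ F is simply connected. Three fibres have type (2,0) or (2,3). They contain curves of square −3, so S is not spin.

For large χ we have 6χ + 400 ≤ 8χ − C₀χ^{2/3}. The second assertion of the theorem therefore follows from Persson's result (1). ∎

### Proof of Theorem 3

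Let u, v ≥ 0 and 0 ≤ w ≤ 3. Take

- 1 + v points of type (0,7),
- u points of type (0,9),
- v + w points of type (0,8),
- 2 + w points of each of the types (1,0) and (2,4).

Put n = 7 + 5u − v + 8j, with j ∈ ℤ. The left side of (4) is 36 + 24u + 12v + 12w + 24j. The left side of (7) is 96 + 48u + 24w + 72j. So both conditions hold.

Proposition 7(a), together with σ = (K² − 2e)/3, gives

$$\delta=107+39u+71v+90w,$$

$$\sigma=8n-72-24u-40v-48w=16(-1+u-3v-3w+4j).$$

In particular δ + σ/16 ≡ 2 + 3w (mod 4).

Let δ\* ≥ 3100 and σ\* ≥ 0 be given, with σ\* divisible by 16. Choose w so that 2 + 3w ≡ δ\* + σ\*/16 (mod 4).

Every integer that is at least 38·70 = 2660 has the form 39u + 71v with u, v ≥ 0. Since δ\* − 107 − 90w ≥ 2723, we can choose u and v so that δ = δ\*. Then σ/16 ≡ σ\*/16 (mod 4), and we choose j so that σ = σ\*.

Since σ\* ≥ 0, the formula for σ gives n ≥ 9. So Lemma 9(b) applies. Propositions 7 and 8 now give the required spin surface. Again S ∖ F is simply connected. ∎

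## 5. Symplectic manifolds: proof of Theorem 4

We apply the construction of [To, §3.7], with the genus two surface there replaced by our fibre. We use the following results.

- Symplectic sums along square-zero symplectic surfaces are symplectic [Go]. A sum of minimal manifolds along surfaces of positive genus is minimal [Us].
- Let T be a Lagrangian torus with meridian 𝔪, and let ℓ be the Lagrangian push-off of an essential simple closed curve on T. For any integer j, Luttinger surgery reglues a neighbourhood of T so that 𝔪ℓ^j bounds a disc. The result is symplectic and has the same e and σ [ADK]. The surgery preserves minimality [HL].

Let S be a surface constructed in the proof of Theorem 1 or Theorem 3, with a Kähler form. Let B_k be a closed surface of genus k ≥ 1, and form the symplectic sum

$$Y=S\,\#_F\,(F\times B_k).$$

It is minimal, and

$$\chi(Y)=\chi(S)+36k,\qquad \sigma(Y)=\sigma(S).\tag{8}$$

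Since S ∖ F is simply connected, van Kampen's theorem gives π₁(Y) = π₁(B_k).

Let 𝒞₁, 𝒞₂ and 𝒞₃ be three systems of simple closed curves in B_k, avoiding the disc used for the sum. Suppose the curves within each system are disjoint and have connected complement. Curves in different systems may cross.

Let (a_r, b_r), for r = 1, 2, 3, be three of the pairs in a standard system of curves on F. The tori a_r × γ, with γ ∈ 𝒞_r, are disjoint Lagrangian tori in Y. Let Y° be the complement of their union.

**Lemma 10.** Each of these tori is homologically essential, and its meridian is trivial in π₁(Y°). Hence π₁(Y°) = π₁(B_k).

**Proof.** Given γ ∈ 𝒞_r, choose a simple closed curve γ′ that crosses γ once and misses the rest of 𝒞_r and the disc. The torus b_r × γ′ meets a_r × γ transversally in one point and misses the other tori. So a_r × γ is essential, and its meridian is a commutator of the two circle factors of b_r × γ′.

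Slide the loop b_r × {pt} along a path in the complement of 𝒞_r until it lies in the summand S ∖ F. This homotopy stays in Y°, and S ∖ F is simply connected. So the loop is null-homotopic in Y°, and the commutator is trivial. ∎

Luttinger surgeries in the directions of the curves γ can therefore impose any relations γ^{j(γ)} = 1 on π₁(B_k), and they impose no others.

**Proof of Theorem 4(a).** Choose a closed oriented smooth 4-manifold with fundamental group G. By [GK] it has a trisection, of some genus k ≥ 1. The three cut systems of the trisection satisfy our hypotheses, and G is the quotient of π₁(B_k) by their curves. Luttinger surgeries with j = 1 turn Y into a minimal symplectic manifold with fundamental group G.

Put C_G = 660 + 36k. Given 8χ ≤ c ≤ 9χ − C_G, set (χ′, c′) = (χ − 36k, c − 288k). Then 8χ′ ≤ c′ ≤ 9χ′ − 660. This forces χ′ ≥ 660, so c′ ≥ 6χ′ + 400. Take S from Theorem 1 with invariants (χ′, c′), and apply (8).

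Finally suppose G = ℤ/j₁ ⊕ ℤ/j₂, with j₁, j₂ ≥ 0. Take k = 1, and let 𝒞₁ = {γ₁} and 𝒞₂ = {γ₂} consist of the two standard circles. Surgeries with coefficients j₁ and j₂ give G, so C_G = 696 suffices. ∎

**Proof of Theorem 4(b).** Let q ≥ 8s + 6271 be odd. Then δ₀ = (q + 1 − 8s)/2 is at least 3136. By Theorem 3, choose a spin surface S with σ = 8s and δ = δ₀ − 36.

Take k = 1, with 𝒞₁ = 𝒞₃ = {γ₁} and 𝒞₂ = {γ₂}. Let X be obtained from Y by the surgeries with j = 1 on a₁ × γ₁ and a₂ × γ₂. Then X is simply connected and symplectic. By (8), it has σ(X) = 8s and χ(X) = 8s + δ₀. Thus b₂⁻(X) = 2χ(X) − 1 − σ(X) = q.

We check that X is spin. On the boundary F × S¹ of a neighbourhood of F, the spin structure of S is the product of a spin structure on F with the bounding structure on S¹. It therefore extends over F × (B₁ ∖ disc), and Y is spin.

Now twist this spin structure by classes in H¹(Y; ℤ/2) = H¹(B₁; ℤ/2). The two surgery curves represent γ₁ and γ₂, so their induced spin structures can be changed independently. Some choice therefore extends over both reglued copies of T² × D². Hence X is spin, with intersection form sE₈ ⊕ qH.

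By Lemma 10, the torus T = a₃ × γ₁ has simply connected complement in X. Its dual torus survives the surgeries, so T is essential. After a perturbation of the symplectic form, T is symplectic [Go, Lemma 1.6]. Also b₂⁺(X) > 1, and X has nonzero Seiberg–Witten invariant by Taubes [Ta].

We now apply knot surgery along T ([FS1], in the form given in [FS2, Lecture 3]). For a knot J, it gives a manifold X_J homeomorphic to X, with

$$SW_{X_J}=SW_X\cdot\Delta_J(t_T^2).$$

Here Δ_J is the Alexander polynomial and t_T is the group ring element of [T]. The manifold X_J is symplectic if J is fibred, and it is nonsymplectic if Δ_J is not monic. Varying J gives infinitely many diffeomorphism types of each kind.

Each X_J is irreducible. Indeed, its Seiberg–Witten invariant is nonzero, so in any connected sum decomposition one summand is negative definite. That summand is spin and simply connected. By the theorems of Donaldson and Freedman, it is homeomorphic to S⁴. Thus sE₈ ⊕ qH has the ∞²-property. ∎
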